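\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,cite}
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\z}{\mathbf z}
\newcommand{\ea}{\epsilon_\alpha}

\title{Finite-time implosion for the three-dimensional compressible Navier--Stokes--Korteweg system with shallow-water viscosity and large adiabatic exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The quantum Navier--Stokes equations with equal viscosity and capillarity constants have global strong solutions for arbitrarily large data. This is known for every adiabatic exponent $\gamma$ in two dimensions, and under an upper bound on $\gamma$ in three. We show that an upper bound is necessary. For every sufficiently large $\gamma$ we construct smooth, compactly supported perturbations of a constant non-vacuum state in $\R^3$, of arbitrarily small energy, whose density and velocity become infinite in finite time. The same holds whenever the capillarity constant is positive and at most the viscosity constant. The singularity is described by an exact self-similar solution of the full system, in which viscosity and capillarity act at leading order. As a consequence, the three-dimensional isentropic Euler equations with artificial viscosity in both conservation laws also have solutions that blow up.
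\end{abstract}

\section{Introduction}
We study whether smooth flows of a viscous capillary fluid in $\R^3$ can break down. The density $\rho$ and the velocity $u$ obey the compressible Navier--Stokes--Korteweg system
\begin{equation}\label{NSK}
\begin{cases}
\partial_t\rho+\nabla\cdot(\rho u)=0,\\
\partial_t(\rho u)+\nabla\cdot(\rho u\otimes u)+\nabla P(\rho)=\nabla\cdot\mathbb S+\nabla\cdot\mathbb K,
\end{cases}
\end{equation}
where $P(\rho)=\rho^\gamma$. With $\mathcal D(u)$ the symmetric part of $\nabla u$, the stresses are given by
\begin{gather*}
\mathbb S=2\mu(\rho)\mathcal D(u)+\lambda(\rho)(\nabla\cdot u)\mathbb I,\\
\nabla\cdot\mathbb K=\nabla\Big(\rho\kappa(\rho)\Delta\rho+\frac{\kappa(\rho)+\rho\kappa'(\rho)}2|\nabla\rho|^2\Big)-\nabla\cdot\big(\kappa(\rho)\nabla\rho\otimes\nabla\rho\big);
\end{gather*}
see Dunn--Serrin \cite{DS}. The quantum Navier--Stokes equations correspond to
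\begin{equation}\label{coef}
\mu(\rho)=\nu\rho,\qquad\lambda(\rho)=0,\qquad\kappa(\rho)=\varepsilon^2/\rho .
\end{equation}

For \eqref{coef}, global weak solutions were constructed by J\"ungel \cite{J}, Antonelli--Spirito \cite{AS} and Lacroix-Violet--Vasseur \cite{LV}. Large strong solutions in several dimensions were obtained only recently, for $\varepsilon=\nu$. Huang--Meng--Zhang \cite{HMZ} treated the torus, and Huang--Gu--Lei \cite{HGL} the whole space with positive far-field density. In two dimensions both papers allow every $\gamma\ge1$. In three dimensions they require $\gamma<7/3$ and $\gamma<8/3$, respectively. The three-dimensional range was then enlarged to $\gamma<11/4$ on the torus by Huang--Meng \cite{HM}, to $\gamma<3$ in bounded domains by Li--L\"u--Zhou \cite{LLZ}, and to $\gamma\le3$, for the system coupled with Poisson's equation, by Huang--Zhou \cite{HZ}. Far-field vacuum is treated in \cite{GHL}, and other power laws with $\varepsilon\le\nu$ in \cite{GHMZ,HLZ}. The exponent $3$ comes from scaling. The equations are invariant under
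\begin{equation}\label{scaling}
(\rho,u)(x,t)\mapsto\big(\ell^{\frac2{\gamma-1}}\rho,\ \ell u\big)(\ell x,\ell^2t),\qquad\ell>0,
\end{equation}
which multiplies the energy by $\ell^{(3-\gamma)/(\gamma-1)}$. These works leave open whether the restriction on $\gamma$ belongs to the methods or to the equations.

In the opposite direction, Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS} constructed imploding solutions for constant viscosity and $\kappa=0$; see also \cite{BCG,CGSS}. For $\mu(\rho)\sim\rho^\theta$ with suitable $\theta<1/2$, implosion was proved by Chen--Liu--Zhu \cite{CLZ} when $\kappa=0$, and by Gu--Huang \cite{GH} for \eqref{NSK} with capillarity. The last paper is the closest to ours. It concerns $\gamma<1+2/\sqrt3$ and a regime in which $2\mu+3\lambda<0$. All these solutions follow an Euler profile at a length scale $(T-t)^{1/r}$ with $r<2$, and the stresses are small perturbations. For \eqref{coef} the viscous length $(T-t)^{1/2}$ is much larger than that scale, so those constructions do not apply.

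From now on we assume \eqref{coef} with $0<\varepsilon\le\nu$. Then \eqref{NSK} reads
\begin{equation}\label{QNS}
\begin{cases}
\partial_t\rho+\nabla\cdot(\rho u)=0,\\
\partial_t(\rho u)+\nabla\cdot(\rho u\otimes u)+\nabla\rho^\gamma=2\nu\nabla\cdot(\rho\mathcal D(u))+\varepsilon^2\nabla\cdot(\rho\nabla^2\log\rho),
\end{cases}
\end{equation}
and we prescribe
\begin{equation}\label{data}
(\rho,u)|_{t=0}=(\rho_0,u_0),\qquad(\rho,u)\to(\bar\rho,0)\ \text{ as }|x|\to\infty,\qquad\bar\rho>0 .
\end{equation}
The initial energy is
\[
E_0=\int_{\R^3}\Big(\frac12\rho_0|u_0|^2+\frac{\rho_0^\gamma-\bar\rho^\gamma-\gamma\bar\rho^{\gamma-1}(\rho_0-\bar\rho)}{\gamma-1}+2\varepsilon^2|\nabla\sqrt{\rho_0}|^2\Big)dx .
\]
A strong solution is one with $\rho>0$ and with $(\rho-\bar\rho,u)$ continuous in time with values in $H^3\times H^2$. Our main result is the following.

\begin{theorem}\label{main}
Let $0<\varepsilon\le\nu$. There exists $\gamma_0>3$, depending only on $\varepsilon/\nu$, with the following property. For all $\gamma\ge\gamma_0$, $\bar\rho>0$ and $E>0$ there are spherically symmetric data with
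\[
\inf\rho_0>0,\qquad\rho_0-\bar\rho,\ u_0\in C_c^\infty(\R^3),\qquad E_0\le E,
\]
for which the strong solution of \eqref{QNS}--\eqref{data} has a finite lifespan $T$. The solution is smooth on $\R^3\times[0,T)$, and for some $C>0$
\begin{equation}\label{rates}
\frac1C\le\frac{\rho(x,t)}{1+(|x|^2+T-t)^{-\frac1{\gamma-1}}}\le C,\qquad
\lim_{t\uparrow T}\sqrt{T-t}\,\|u(t)\|_{L^\infty}\in(0,\infty).
\end{equation}
Moreover, with $(\rho_*,u_*)$ as in Theorem \ref{profile},
\begin{equation}\label{asymp}
\begin{gathered}
\Big|\log\frac{\rho(x,t)}{\rho_*(x,t-T)}\Big|\le C(|x|^2+T-t)^{\frac14},\\
|u(x,t)-u_*(x,t-T)|\le C(T-t)^{-\frac14}.
\end{gathered}
\end{equation}
\end{theorem}

\begin{theorem}\label{profile}
Let $0<\varepsilon\le\nu$ and $\gamma\ge\gamma_0$. Then \eqref{QNS} has a smooth spherically symmetric solution $(\rho_*,u_*)$ on $\R^3\times(-\infty,0)$, with $\rho_*>0$, which is invariant under \eqref{scaling}. There are $A_1,A_2>0$ such that, for $x\ne0$,
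\[
\lim_{t\uparrow0}\rho_*(x,t)=A_1|x|^{-\frac2{\gamma-1}},\qquad\lim_{t\uparrow0}u_*(x,t)=-A_2\frac x{|x|^2}.
\]
\end{theorem}

\begin{remark}
The case $\varepsilon=\nu=1$ is exactly the Cauchy problem of \cite{HGL}, and our data belong to the class considered there. Thus the three-dimensional theorem of \cite{HGL} is false for large $\gamma$, even for small energy, although its two-dimensional counterpart holds for all $\gamma$. By \eqref{rates}, no vacuum forms. Symmetry is not essential: Proposition \ref{stab} shows that the blow-up survives non-symmetric perturbations of the data, after a correction from a fixed finite-dimensional space.
\end{remark}

\begin{remark}
The proof is asymptotic in $\gamma$ and gives no realistic value of $\gamma_0$. We do not decide the range $3<\gamma<\gamma_0$. Our mechanism needs the function $F$ in \eqref{F} to change sign, which it cannot do if $3<\gamma<7+4\sqrt2$.
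\end{remark}

When $\varepsilon=\nu$, the pair $(\rho,\mathbf m)$ with $\mathbf m=\rho u+\nu\nabla\rho$ solves the isentropic Euler equations with artificial viscosity (see \cite{J,HZ}, or \eqref{veq} below):
\begin{equation}\label{AV}
\partial_t\rho+\nabla\cdot\mathbf m=\nu\Delta\rho,\qquad
\partial_t\mathbf m+\nabla\cdot\frac{\mathbf m\otimes\mathbf m}\rho+\nabla\rho^\gamma=\nu\Delta\mathbf m .
\end{equation}
In one dimension, invariant regions keep the density of this system bounded. Theorem \ref{main} shows that no such bound holds in three dimensions.

\begin{corollary}
Let $\nu,\bar\rho>0$ and $\gamma\ge\gamma_0(1)$. There are data with $\inf\rho_0>0$ and $\rho_0-\bar\rho,\ \mathbf m_0\in C_c^\infty(\R^3)$ for which the density of the smooth solution of \eqref{AV} becomes unbounded in finite time.
\end{corollary}

We use the effective velocity of \cite{J,AS}. Let $c_\pm=\nu\pm\sqrt{\nu^2-\varepsilon^2}$. Dividing $x$ and $u$ by $\sqrt{c_-}$, and $\rho^{\gamma-1}$ by $c_-$, we may assume that
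\[
c_-=1,\qquad D:=c_+\ge1,\qquad2\nu=1+D,\qquad\varepsilon^2=D .
\]
Here $D$ depends only on $\varepsilon/\nu$. Set
\[
\alpha=\frac1{\gamma-1},\qquad\sigma=\log\rho,\qquad v=u+D\nabla\sigma,\qquad p=P'(\rho)=\gamma e^{\sigma/\alpha}.
\]
The continuity equation gives $\rho(\partial_t+u\cdot\nabla)\partial_i\sigma=-\partial_j(\rho\,\partial_iu_j)$. Since $\varepsilon^2=D(2\nu-D)$, it follows that
\begin{equation}\label{veq}
\rho(\partial_t+u\cdot\nabla)v_i+\partial_iP=\partial_j\big(\nu\rho\,\partial_jv_i+(\nu-D)\rho\,\partial_iv_j\big).
\end{equation}
For positive density, \eqref{QNS} is therefore equivalent to the semilinear parabolic system
\begin{equation}\label{par}
\left\{\begin{aligned}
\partial_t\sigma&=D\Delta\sigma-\nabla\cdot v+(D\nabla\sigma-v)\cdot\nabla\sigma,\\
\partial_tv_i&=\nu\Delta v_i+(\nu-D)\partial_i\nabla\cdot v-p\,\partial_i\sigma\\
&\quad+\big((\nu+D)\nabla\sigma-v\big)\cdot\nabla v_i+(\nu-D)\nabla\sigma\cdot\partial_iv .
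\end{aligned}\right.
\end{equation}
The proof has two parts.

\smallskip\noindent\textbf{Construction of the profile.}

In the variable $y=|x|/\sqrt{-t}$, the profile has a core of negligible pressure, bounded by a viscous shock at $y\sim\sqrt{\log\gamma}$. Outside the shock, an almost incompressible flow falls inward. This picture is inspired by the collapsing cavities of Rayleigh \cite{R} and Hunter \cite{Hu}, and by Zababakhin's study of viscous collapse \cite{Z}. For the defocusing Schr\"odinger equation, which corresponds to $\nu=0$, blow-up is proved in \cite{MRRS2,BCGS,OA}; the last of these also takes a large power to obtain self-similar blow-up.

We shoot inward from infinity with two parameters. One of them is the limit $b$ of a Bernoulli function $B$. In place of a local analysis at the sonic point, we use sign properties of a pair of first-order equations. They show that the normalized velocity at the shock is about $b^{3/2}$, up to logarithms. Across the shock $B$ drops by about $\alpha b^3$, and regularity at the origin requires it to drop almost to zero. This balance gives a change of sign as $b$ passes $\alpha^{-1/2}$. The position of the shock gives a second change of sign, and the Poincar\'e--Miranda theorem yields a profile.

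\smallskip\noindent\textbf{Data of finite energy.}

The self-similar solution has infinite energy, and its density vanishes at infinity. We replace it by a constant state far away. The linearized flow has finitely many unstable directions, which we remove by Brouwer's theorem, following the scheme of \cite{BK,MZ,CRS,MRRS}.

\smallskip
Section 2 collects the profile equations and the local existence results. Sections 3 and 4 treat the outer and the inner region, and prove Theorem \ref{profile}. Section 5 contains the stability estimates, and Section 6 the proof of Theorem \ref{main}.

\section{Preliminaries}
\subsection{The profile equations}
For $t<0$ and $y=|x|/\sqrt{-t}$ we look for a solution of the form
\begin{equation}\label{ansatz}
p_*=\frac{H(y)}{-t},\qquad v_*=\frac{\alpha V(y)}{\sqrt{-t}}\frac x{|x|},\qquad u_*=\frac{\alpha U(y)}{\sqrt{-t}}\frac x{|x|}.
\end{equation}
Write $S=H'/H$ and
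\[
k=1+D,\qquad U=V-DS,\qquad w=\frac y2+\alpha U .
\]
As $v_*$ is a gradient, $\eqref{par}_2$ becomes
\begin{equation}\label{V2}
V''=\Big(\frac y2-\frac2y+\alpha(V-kS)\Big)V'+\Big(\frac12+\frac2{y^2}\Big)V+HS .
\end{equation}
We define $B$ by the first equation below. Then \eqref{par} is equivalent to
\begin{equation}\label{ODE}
\left\{\begin{aligned}
V'+\tfrac2yV&=\tfrac y2V+\tfrac\alpha2V^2+H+B,\\
D\big(S'+\tfrac2yS\big)&=1+V'+\tfrac2yV+wS,\\
H'&=SH,\\
B'&=-k\alpha SV' .
\end{aligned}\right.
\end{equation}
We regard \eqref{ODE} as a first-order system for $(V,S,H,B)$, which also makes sense for $H\equiv0$. Its second equation can be written as
\begin{equation}\label{mass}
(y^2U)'=-y^2(1+wS).
\end{equation}
With $N_1=H+\frac\alpha2V^2$ and $N_2=N_1+\alpha US$, the first two equations read
\begin{equation}\label{lin}
V'+\frac2yV-\frac y2V=B+N_1,\qquad D\Big(S'+\frac2yS\Big)-\frac y2S=1+\frac y2V+B+N_2 .
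\end{equation}

Our sign arguments use the quantities
\[
K=1+V'+\frac{2V-DS}y,\qquad\omega=-\frac Vy .
\]
Differentiating $K$ and using \eqref{V2} and $\eqref{ODE}_2$, we find
\begin{equation}\label{SK}
DS'=mS+K,\qquad K'=nK+QS+F,
\end{equation}
where
\begin{gather}
m=w-\frac Dy,\qquad n=\frac y2-\frac1y+\alpha(V-kS),\notag\\
Q=H+k\alpha(1-2\omega)+(D-1)\Big(\frac12-\alpha\omega\Big)+\frac{2D}{y^2}-\frac{\alpha D^2S}y,\label{Q}\\
F=y\Phi(\omega),\qquad\Phi(\omega)=\frac{\omega-1}2+\alpha\omega(1-2\omega).\label{F}
\end{gather}

The next two lemmas provide the solutions that will be matched at $y=1$.

\begin{lemma}\label{infty}
For $b>0$ and $\eta\ge0$, system \eqref{ODE} has a solution near $y=\infty$ with $S'=O(y^{-2})$ and
\begin{equation}\label{limits}
B\to b,\qquad y^2H\to\eta,\qquad yV\to-2b,\qquad y^2V'\to2b,\qquad yS\to-2 .
\end{equation}
For fixed $\alpha$ and for $(b,\eta)$ in a compact set, these solutions exist on a common interval $[Y,\infty)$ and depend continuously on $(b,\eta)$, and the limits are uniform. One has $H>0$ if $\eta>0$, and $H\equiv0$ if $\eta=0$.
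\end{lemma}
\begin{proof}
Put $\hat V=yV$, $\hat H=y^2H$, $\varphi=\hat V'$ and $\psi=S+2/y$. Since $y^2V'=y\varphi-\hat V$ and $yS=y\psi-2$, equations \eqref{V2} and $\eqref{ODE}_{2,3}$ take the form
\[
\varphi'=\frac y2\varphi+\frac{\mathcal P_1}{y^2},\qquad D\psi'=\frac y2\psi+\frac{\mathcal P_2}{y^2},\qquad\hat H'=\psi\hat H,
\]
where $\mathcal P_1,\mathcal P_2$ are polynomials in $(\hat V,\hat H,y\varphi,y\psi)$. Set $\hat V=-2b-\int_y^\infty\varphi$ and $\hat H=\eta\exp(-\int_y^\infty\psi)$. It remains to solve
\[
\varphi=-\int_y^\infty e^{\frac{y^2-\tau^2}4}\frac{\mathcal P_1}{\tau^2}\,d\tau,\qquad
\psi=-\frac1D\int_y^\infty e^{\frac{y^2-\tau^2}{4D}}\frac{\mathcal P_2}{\tau^2}\,d\tau .
\]
On the unit ball of the norm $\sup_{y\ge Y}y^2(|\varphi|+|\psi|)$, the $\mathcal P_i$ are bounded and Lipschitz with values in $L^\infty$, uniformly for $Y\ge1$. Moreover $\int_y^\infty e^{(y^2-\tau^2)/4j}\tau^{-2}d\tau\le2jy^{-3}$. Hence the right-hand side is a uniform contraction of this ball for large $Y$, and its fixed point satisfies $\varphi,\psi=O(y^{-3})$. Defining $B$ by $\eqref{ODE}_1$, we obtain all the assertions.
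\end{proof}

From here to the end of Section 4, $\alpha$ is small in terms of $D$. In the estimates for \eqref{ODE}, the constants $c,C$ and those in $O(\cdot)$ depend only on $D$. The symbol $o(\cdot)$ refers to $\alpha\to0$, uniformly in all other parameters.

\begin{lemma}\label{origin}
For $|\beta|\le1$ and $0<h\le\alpha$, system \eqref{ODE} has a solution $(V^0,S^0,H^0,B^0)$ on $(0,1]$ with $B^0(1)=\beta$ and $H^0(1)=h$, such that $H^0(|x|)$ and $V^0(|x|)x/|x|$ are smooth at $x=0$ and $H^0(0)>0$. It depends continuously on $(\beta,h)$, and
\begin{equation}\label{reg}
V^0(1)=c_1'\beta+O(\alpha),\qquad S^0(1)=c_D'+O(|\beta|+\alpha),
\end{equation}
where $c_1',c_D'>0$ are independent of $\alpha$.
\end{lemma}
\begin{proof}
For $j\in\{1,D\}$, the operator
\[
\mathcal T_jf(y)=\frac1j\int_0^y\frac{\tau^2}{y^2}\,e^{\frac{y^2-\tau^2}{4j}}f(\tau)\,d\tau
\]
is bounded from $C[0,1]$ into the space of $C^1[0,1]$ functions vanishing at $0$. In view of \eqref{lin}, we solve
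\[
V=\mathcal T_1(B+N_1),\qquad S=\mathcal T_D\Big(1+\frac y2\mathcal T_1(B+N_1)+B+N_2\Big)
\]
in that space, with $B=\beta+k\alpha\int_y^1SV'$ and $H=h\exp(-\int_y^1S)$. Every term that depends on $(V,S)$ carries a factor $\alpha$ or $h$. The contraction principle on a ball of fixed large radius gives the solution, its continuity in $(\beta,h)$, and \eqref{reg} with $c_j'=(\mathcal T_j1)(1)$.

Let $\mathbf V=V(|x|)x/|x|$ and $\Sigma=\log H(|x|)$. For $0<|x|<1$ they satisfy
\begin{align*}
\Delta\mathbf V&=\tfrac12(\mathbf V+x\cdot\nabla\mathbf V)+\alpha(\mathbf V-k\nabla\Sigma)\cdot\nabla\mathbf V+\nabla e^\Sigma,\\
D\Delta\Sigma&=1+\nabla\cdot\mathbf V+\big(\tfrac x2+\alpha(\mathbf V-D\nabla\Sigma)\big)\cdot\nabla\Sigma .
\end{align*}
Since $\mathbf V$ and $\nabla\Sigma$ are Lipschitz, these equations hold weakly across the origin. Interior elliptic regularity then gives smoothness.
\end{proof}

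\subsection{Some facts on the parabolic system}
Let $Z=(\nabla\sigma,v)$. By \eqref{par},
\begin{equation}\label{Zeq}
\partial_tZ=\mathcal AZ+\mathcal B(Z,\nabla Z)-(0,p\nabla\sigma),
\end{equation}
where $\mathcal B$ is bilinear with constant coefficients, and
\[
\mathcal A(g,v)=\big(D\Delta g-\nabla\nabla\cdot v,\ \nu\Delta v+(\nu-D)\nabla\nabla\cdot v\big).
\]
The symbol of $\mathcal A$ is a homogeneous quadratic polynomial with eigenvalues $-D|\xi|^2$, $-\nu|\xi|^2$ and $-|\xi|^2$. Hence
\begin{equation}\label{kernel}
e^{t\mathcal A}f=t^{-3/2}\,\Gamma(\cdot/\sqrt t)*f
\end{equation}
for a matrix $\Gamma$ of Schwartz functions. If the first component of $f$ is a gradient, so is that of $e^{t\mathcal A}f$. We write $H^\infty=\bigcap_lH^l(\R^3)$.

\begin{lemma}\label{local}
Let $\bar\sigma\in\R$. Data with $(\sigma-\bar\sigma,v)\in H^\infty$ generate a smooth maximal solution of \eqref{par} in this class. It depends continuously on the data and is unique among strong solutions. It can be continued as long as $\|Z\|_{W^{1,\infty}}$ remains bounded.
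\end{lemma}
\begin{proof}
For $l\ge2$, the nonlinear terms of \eqref{par} are locally Lipschitz from $H^{l+1}\times H^l$ to $H^l\times H^{l-1}$. The linear flow maps the second space into the first with norm $O(t^{-1/2})$ for $t\le1$. Duhamel's formula gives existence, uniqueness and continuous dependence. If $\|Z\|_{W^{1,\infty}}$ is bounded on a finite interval, then so is $\|\sigma\|_{L^\infty}$, by $\eqref{par}_1$. Moser's inequalities then bound the nonlinear terms linearly in the $H^{l+1}\times H^l$ norm, and Gronwall's inequality bounds this norm for every $l$.
\end{proof}

\section{A priori estimates: The outer region}
Fix
\[
L=\log\frac1\alpha,\qquad a_1=\sqrt{DL},\qquad a_2=2\sqrt{DL},\qquad b_1=\alpha^{-2/5},\qquad b_2=\alpha^{-3/5}.
\]
For $b\in[b_1,b_2]$ and $\eta\ge0$, we continue the solution of Lemma \ref{infty} toward smaller $y$. In this section we follow it until $S$ vanishes, and we write $s=-S$. Note that $a_1\to\infty$, $b\to\infty$ and $\alpha b\to0$ as $\alpha\to0$.

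\begin{definition}
An interval $(y_1,\infty)$ with $y_1\ge a_1$ is admissible if the solution exists on it and satisfies $S<0$ and $\alpha|V|\le1$. We denote by $\mathcal G$ the set of $(b,\eta)$ for which there is $a=a(b,\eta)\ge a_1$ such that $(a,\infty)$ is admissible, the solution extends to $y=a$, and $S(a)=0$.
\end{definition}

\begin{lemma}\label{basic}
On an admissible interval we have $V<0<V'$, $B\le b$, and
\begin{gather}
V'\le H+b,\qquad|V|\le(2+o(1))\frac{H+b}y,\qquad Ds\le|V|+\frac{3D}y,\label{b1}\\
w,\ m,\ n=\frac y2+O(1),\qquad0<Q=H+O(1).\label{b2}
\end{gather}
If in addition $B\ge b/2$ on the interval, then at its points
\begin{equation}\label{b3}
y^2|V|\ge\tfrac15b^{3/2}\qquad\text{whenever }y\le\sqrt{b/2}.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{limits}, $V<0<V'$ near infinity. At a largest zero of $V'$ we would have $V<0$ and $V''\ge0$, contrary to \eqref{V2}. So $V<0<V'$ throughout, and $B$ is increasing. The first two bounds in \eqref{b1} follow from
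\[
0<V'=H+B-\Big(\frac y2-\frac2y-\frac\alpha2|V|\Big)|V| .
\]
By \eqref{mass},
\begin{equation}\label{yU}
(yU)'=y(ws-1)-U,
\end{equation}
and $yU\to-2(b-D)$ at infinity. At a largest point with $yU=3D$ we would have $(yU)'\le0$. But there $w\ge y/2$ and $s\ge U/D=3/y$, so the right side of \eqref{yU} is positive. Thus $V<U<3D/y$, which gives the third bound.

It follows that $\alpha|U|+\alpha s\le C$. Together with $\alpha\omega\le1/y$, this yields the expansions in \eqref{b2}. Finally, $Q>0$ by \eqref{Q}, because
\[
2k\alpha\omega\le6k\alpha(H+b)y^{-2}\le H+y^{-2}.
\]

Now assume $B\ge b/2$. Then \eqref{lin} gives $(y^2e^{-y^2/4}V)'\ge\frac b2y^2e^{-y^2/4}$. Integrating over $(y,\infty)$, we get $|V|\ge b/y$. At a largest point with $yU=-b/2$ we would have $Ds\ge b/(2y)$, and the right side of \eqref{yU} would again be positive. Hence $yU<-b/2$. Also $(y^2U)'\ge-y^2$ by \eqref{mass}. For $y\le\tau:=\sqrt{b/2}$ we conclude that
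\[
y^2V\le y^2U\le\tau^2U(\tau)+\tfrac13\tau^3\le-\tfrac23\tau^3\le-\tfrac15b^{3/2}.\qedhere
\]
\end{proof}

The sonic line of the inviscid equations is close to $H=y^2/4$. The next proposition says that $S$ cannot return to zero after the solution has gone well past this line at a radius much larger than $\sqrt b$.

\begin{proposition}\label{sonic}
Let $(b,\eta)\in\mathcal G$ and $y_*=10\sqrt b$. Then
\[
K(a)=DS'(a)<0,\qquad a<y_*,\qquad H(y_*)\le45b .
\]
\end{proposition}
\begin{proof}
\textbf{Step 1: The zero of $S$ is simple.} Clearly $K(a)=DS'(a)\le0$. Since $K\to1$ at infinity and $QS\le0$, the second equation in \eqref{SK} shows that, for $y_1\ge a$,
\begin{equation}\label{Kpos}
F<0\ \text{ on }(y_1,\infty)\quad\Longrightarrow\quad K>0\ \text{ on }[y_1,\infty).
\end{equation}
The function $\omega$ is strictly decreasing, and $\Phi'(\omega)=\frac12+\alpha-4\alpha\omega>0$. So $F/y$ is strictly decreasing, and \eqref{Kpos} forces $F(a)>0$. If $K(a)=0$, then $S(a)=S'(a)=0$ and $DS''(a)=F(a)>0$. This contradicts $S<0$ on $(a,\infty)$. Hence $K(a)<0$.

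\textbf{Step 2: Crossing the sonic line.} By \eqref{b1} and \eqref{F},
\begin{equation}\label{Fneg}
y\ge y_*,\quad H\le0.45y^2\quad\Longrightarrow\quad\omega\le0.92+o(1),\quad F\le-0.03y .
\end{equation}
The quotient $H/y^2$ decreases to zero. Suppose, for a contradiction, that $H(y_3)=0.45y_3^2$ for some $y_3\ge\max\{a,y_*\}$. Let $y_2>y_3$ be the point where $H=0.3y^2$. By \eqref{Kpos} and \eqref{Fneg}, $K>0$ on $[y_3,\infty)$.

Put $G=K+0.51Dys$. From \eqref{SK},
\[
-G'=(0.51y-n)K+(Q-0.51ym-0.51D)s-F .
\]
By \eqref{b2}, the coefficient of $s$ is at least $H-0.26y^2$. Therefore
\begin{equation}\label{Gineq}
-G'\ge\frac y{200}K+\frac1{10}Hs-F\qquad\text{wherever }a\le y\le y_2\text{ and }K\ge0 .
\end{equation}
Since $H'=-Hs$, it follows from \eqref{Fneg} and \eqref{Gineq} that $G-\frac1{20}(H-0.3y^2)$ is nonincreasing on $[y_3,y_2]$. It is positive at $y_2$, so $G(y_3)>H(y_3)/60$.

\textbf{Step 3: The inequalities $K>0$ and $G>H/60$ persist.} On $[a,y_3]$ we have $H\ge45b$ and $H\ge0.45y^2$. Hence $F\le|V|\le3H/y$ there. Consider a point of this interval at which $K\ge0$ and $G\ge H/60$. By \eqref{Gineq},
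\[
-\Big(G-\frac H{60}\Big)'\ge\frac y{200}K+\frac1{12}Hs-F\ge cyG-\frac{3H}y>0,
\]
because $y\ge a_1$ is large. If moreover $K=0$ at this point, then $s\ge cH/y$, and
\[
-K'=Qs-F\ge(cH-3)\frac Hy>0 .
\]
Consequently there is no largest point in $[a,y_3]$ at which $K$ or $G-H/60$ vanishes. Thus $K(a)>0$, contrary to Step 1.

We have shown that $H<0.45y^2$ for all $y\ge\max\{a,y_*\}$. Since $F(a)>0$, \eqref{Fneg} gives $a<y_*$, and the bound on $H(y_*)$ follows.
\end{proof}

We can now estimate the state at $y=a$. From here on we write $M=|V(a)|$.

\begin{proposition}\label{size}
There is $\eta_2=\eta_2(\alpha,D)$ such that every $(b,\eta)\in\mathcal G$ satisfies
\[
\eta<\eta_2,\qquad\frac b2\le B\le b\ \text{ on }[a,\infty),\qquad H(a)\le aM,\qquad M\le Cb^{3/2}.
\]
If $a\le a_2$, then also $M\ge cb^{3/2}/L$.
\end{proposition}
\begin{proof}
Let $y_0$ be the smallest $y\ge a$ with $H(y)\le45b$. By Proposition \ref{sonic}, $y_0\le y_*$. On $[y_0,\infty)$, \eqref{b1} gives $|V|+s\le Cb/y$. On $[a,y_0)$ it gives $sV'\le2sH=-2H'$. Hence
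\begin{equation}\label{Bdrop}
b-B(a)=k\alpha\int_a^\infty sV'\,dy\le C\alpha b^2+2k\alpha H(a).
\end{equation}
On the other hand, $K(a)<0$ and $\eqref{ODE}_1$ imply $H(a)+B(a)<aM/2$. Since $\alpha b=o(1)$, the two inequalities yield
\[
H(a)\le aM\le10\sqrt b/\alpha .
\]
Inserting this into \eqref{Bdrop}, we get $b-B(a)=o(b)$. In particular $B\ge b/2$, and the lower bound for $M$ follows from \eqref{b3}.

Next, $\int_a^{y_0}s\,dy$ is either zero or equal to $\log\frac{H(a)}{45b}\le L$. Since $U(a)=V(a)$, integration of \eqref{mass} gives
\[
a^2M\le y_0^2|V(y_0)|+\int_a^{y_0}y^2ws\,dy\le CLb^{3/2}.
\]
As $a^2\ge L$, this is the upper bound for $M$.

Finally, let $\eta>0$ and $J=(y^2H)^\alpha w/y$. By \eqref{mass} and \eqref{b2},
\[
(\log J)'=\Big(\frac32-\alpha\Big)\Big(\frac1w-\frac2y\Big)\le\frac C{y^2}.
\]
Therefore $\eta^\alpha/2=J(\infty)\le CJ(y_*)\le C$.
\end{proof}

Let $\mathcal Q=[b_1,b_2]\times[0,\eta_2]$, and extend $a$ to $\mathcal Q$ by setting $a=a_1$ outside $\mathcal G$.

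\begin{proposition}\label{top}
The set $\mathcal G$ is closed, and $a$ is continuous on $\mathcal Q$. One has $a>a_2$ on the side $\eta=0$, and $a=a_1$ on the side $\eta=\eta_2$.
\end{proposition}
\begin{proof}
Take a convergent sequence in $\mathcal G$ along which $a$ tends to some $a_\infty$. By Lemma \ref{basic} and Proposition \ref{size}, the corresponding solutions are uniformly bounded on their intervals $[a,\infty)$, and $\alpha|V|\le C\alpha^{1/10}$. The limit solution therefore exists on $[a_\infty,\infty)$, with $S\le0$, $S(a_\infty)=0$ and $\alpha|V|<1$. Its parameters belong to $\mathcal G$. By Proposition \ref{sonic}, $S$ changes sign at its largest zero, so this zero is $a_\infty$. Since $a$ is bounded, we conclude that $\mathcal G$ is closed and that $a$ is continuous on $\mathcal G$. The zero is simple and $\alpha M<1$, so the set $\{a>a_1\}$ is open in $\mathcal Q$ by continuous dependence. Hence $a$ is continuous on $\mathcal Q$.

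The side $\eta=\eta_2$ does not meet $\mathcal G$. Let $\eta=0$, and let $y_1\ge\sqrt b/30$ be minimal such that $(y_1,\infty)$ is admissible. On this interval \eqref{b1} gives
\[
|V|\le3b/y,\qquad s\le C\sqrt b,\qquad b-B\le C\alpha b .
\]
So the solution extends to $y_1$, and $\alpha|V(y_1)|<1$. If $y_1=\sqrt b/30$, then $y_1^2|V(y_1)|\le b^{3/2}/10$, contrary to \eqref{b3}. Thus $S(y_1)=0$, and $a=y_1>\sqrt b/30>a_2$.
\end{proof}

\section{The inner region and the profile}
Throughout this section the parameters lie in the compact set
\[
\Omega=\{(b,\eta)\in\mathcal G:\ a\le a_2\}.
\]
There $\eta>0$ and $a$ is comparable to $\sqrt L$. By Proposition \ref{size},
\begin{equation}\label{Msize}
cb^{3/2}L^{-1}\le M\le Cb^{3/2},\qquad\alpha M\le C\alpha^{1/10},\qquad b\le CL\alpha^{1/5}M .
\end{equation}
We write $\ea$ for a number of the form $\alpha^{1/10}L^C$, where $C$ may change from line to line. We first show that the pressure becomes negligible within a thin layer.

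\begin{lemma}\label{layer}
The solution extends to $a'=a-L^{-2}$, and
\begin{gather*}
V(a')=-(1+o(1))M,\qquad0<S(a')\le M,\\
B(a')-B(a)=o(\alpha M^2),\qquad\log H(a')\le-cML^{-6}.
\end{gather*}
\end{lemma}
\begin{proof}
Since $S'(a)<0$, the inequalities
\begin{equation}\label{boot1}
0<S<M,\qquad|V+M|<M/2,\qquad|B|<M
\end{equation}
hold just to the left of $a$. Consider a subinterval of $[a',a)$ with right endpoint $a$ on which they hold. There $H\le H(a)\le aM$, so \eqref{ODE} gives $|V'|+|S'|\le CaM$. Hence
\[
|V+M|+S\le CML^{-3/2},\qquad|B-B(a)|\le C\alpha M^2L^{-3}.
\]
By \eqref{Q}, \eqref{F} and \eqref{Msize},
\[
Q\ge2Dy^{-2}-C\alpha M>0,\qquad F\ge M/5,\qquad|m|+|n|\le Ca .
\]
Since $aL^{-2}=o(1)$, the integrating factors in \eqref{SK} are $1+o(1)$. Starting from $K(a)<0$ and $S(a)=0$, we obtain
\[
K(y)\le-cM(a-y),\qquad S(y)\ge cM(a-y)^2 .
\]
Thus \eqref{boot1} persists down to $a'$. Finally, $\log H(a')\le\log(aM)-\int_{a'}^aS\,dy\le-cML^{-6}$.
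\end{proof}

For $1\le y\le a'$ and $j\in\{1,D\}$, define
\[
\mathcal I_jf(y)=\frac1j\int_y^{a'}\frac{\tau^2}{y^2}\,e^{\frac{y^2-\tau^2}{4j}}f(\tau)\,d\tau .
\]
These operators have norm at most $a^3$ on $L^\infty$. Equations \eqref{lin} become
\begin{equation}\label{duh}
V=V_1-\mathcal I_1(B+N_1),\qquad S=S_1-\mathcal I_D\Big(1+\frac y2(V-V_1)+B+N_2\Big),
\end{equation}
where
\[
V_1=V(a')\frac{a'^2}{y^2}e^{\frac{y^2-a'^2}4}<0,\qquad
S_1=S(a')\frac{a'^2}{y^2}e^{\frac{y^2-a'^2}{4D}}+\mathcal I_D\Big(\frac y2|V_1|\Big)>0 .
\]
On $[1,a']$ the functions $y^{-2}e^{y^2/4j}$ are largest at $a'$. Hence $|V_1|\le2M$ and $S_1\le CL^2M$.

\begin{proposition}\label{jump}
The solution extends to $y=1$. On $[1,a']$ it satisfies
\begin{equation}\label{crude}
|V|+|S|\le L^3M,\qquad|V'|\le L^4M,\qquad0<H\le\alpha .
\end{equation}
The value $B_0=B(1)$ obeys
\begin{equation}\label{B0}
\frac b2-L^8\alpha M^2\le B_0\le b-c\alpha M^2 .
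\end{equation}
\end{proposition}
\begin{proof}
We move to the left from $a'$ as long as $|V|+|S|<L^3M$, $|B|<M$ and $H<\alpha$. Then \eqref{ODE} gives $|V'|\le L^4M$ and $|B-B(a)|\le L^8\alpha M^2$. By \eqref{Msize}, $1+|B|+|N_1|+|N_2|\le\ea M$. So \eqref{duh} and \eqref{lin} yield
\begin{equation}\label{close}
|V-V_1|+|V'-V_1'|+|S-S_1|\le\ea M .
\end{equation}
Since $S_1>0$, we also have
\[
\log H(y)=\log H(a')-\int_y^{a'}S\,d\tau\le-cML^{-6}+\ea M\le-2L .
\]
All three assumptions are strictly improved, so they hold down to $y=1$. This proves \eqref{crude} and the first inequality in \eqref{B0}.

By $\eqref{ODE}_4$, Lemma \ref{layer} and \eqref{close},
\[
B_0=B(a)-k\alpha\int_1^{a'}\Big(\frac y2-\frac2y\Big)|V_1|S_1\,dy+o(\alpha M^2).
\]
On $[1,2]$ we have $|V_1|\le\ea M$, because $e^{-a^2/4}\le\alpha^{1/4}$. On $[2,a']$ the integrand is nonnegative. On $[a'-2/a,a']$ we have $|V_1|\ge cM$, and therefore $S_1\ge cM$ on $[a'-2/a,a'-1/a]$. The integral is thus at least $cM^2$.
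\end{proof}

Near $y=1$ we need more precision than \eqref{close} provides. Put
\[
\Lambda=S_1(1),\qquad M_0=Me^{-\frac{a^2}{4D}},\qquad c_j=\frac1j\int_1^\infty\tau^2e^{\frac{1-\tau^2}{4j}}d\tau\quad(j=1,D).
\]

\begin{proposition}\label{fine}
One has $cM_0\le\Lambda\le L^CM_0$, and
\begin{equation}\label{at1}
\begin{aligned}
V(1)&=-c_1B_0+o(1+\Lambda+|B_0|),\\
S(1)&=\Lambda-c_D+O(|B_0|)+o(1+\Lambda).
\end{aligned}
\end{equation}
\end{proposition}
\begin{proof}
Let $W(y)=M_0e^{y^2/4D}+1+|B_0|$. This function is increasing, while $We^{-y^2/4j}$ is nonincreasing for $j=1,D$. Hence $\mathcal I_jW\le a^3W$. In the same way, $|V_1|+S_1\le L^CM_0e^{y^2/4D}$, which gives the upper bound for $\Lambda$.

Let $X=\max_{[1,a']}(|V|+|S|)/W$. By \eqref{crude} and \eqref{Msize},
\[
|B-B_0|\le k\alpha L^4M\int_1^y|S|\,d\tau\le\ea XW,\qquad|N_1|+|N_2|\le\ea(1+X)W .
\]
Then \eqref{duh} gives $X\le L^C+\ea X$, so that $X\le L^C$. Using \eqref{duh} again, we obtain
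\begin{equation}\label{exp}
\begin{aligned}
V&=V_1-B_0\,\mathcal I_11+O(\ea W),\\
S&=S_1-\mathcal I_D1-B_0\,\mathcal I_D\Big(1-\frac y2\mathcal I_11\Big)+O(\ea W).
\end{aligned}
\end{equation}
Here $0\le\mathcal I_11\le C/y$ and $(\mathcal I_j1)(1)=c_j+o(1)$. Furthermore,
\[
\Lambda\ge\frac{|V_1(1)|}{2D}\int_1^{a'}\tau\,e^{(1-\frac1D)\frac{\tau^2-1}4}\,d\tau .
\]
Since $D\ge1$, the integral is at least $ca^2$, so $V_1(1)=o(\Lambda)$. Restricting the integral to $[a'-1/a,a']$ gives $\Lambda\ge cM_0$. Thus $W(1)\le C(1+\Lambda+|B_0|)$, and \eqref{at1} follows from \eqref{exp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{profile}]
For $(b,\eta)\in\Omega$, let $\beta$ be the point of $[-1,1]$ nearest to $B_0$. Take the solution of Lemma \ref{origin} with this $\beta$ and with $h=H(1)$. The mismatches
\[
q_1=V^0(1)-V(1),\qquad q_2=S(1)-S^0(1)
\]
are continuous on $\Omega$. By \eqref{reg} and \eqref{at1},
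\begin{equation}\label{q1}
q_1=c_1B_0+c_1'\beta+o(1+\Lambda+|B_0|).
\end{equation}
Since $\beta$ and $B_0$ have the same sign,
\begin{equation}\label{q2}
q_1=0\quad\Longrightarrow\quad B_0=o(1+\Lambda),\quad q_2=\Lambda-c_D-c_D'+o(1+\Lambda).
\end{equation}

\textbf{Step 1: Signs on the boundary.} On $\Omega$ we have $\Lambda\le L^C\alpha^{1/4}M$. We use \eqref{Msize} and \eqref{B0}.

If $b=b_1$, then $\alpha M^2\le C\alpha^{1/5}b$ and $\Lambda\le L^C\alpha^{1/20}b$. So $B_0\ge b/3$ and $1+\Lambda=o(B_0)$. Hence $q_1>0$.

If $b=b_2$, then $\alpha M^2\ge c\alpha^{-1/5}L^{-2}b$ and $\alpha M\ge c\alpha^{1/10}L^{-1}$. So $B_0\le-c\alpha M^2$ and $1+\Lambda=o(|B_0|)$. Hence $q_1<0$.

If $a=a_1$, then $\Lambda\ge c\alpha^{1/4}M\to\infty$. If $a=a_2$, then $\Lambda\le L^C\alpha M\to0$. Let $\mathcal Z\subset\Omega$ be the zero set of $q_1$. By \eqref{q2}, at points of $\mathcal Z$ we have $q_2>0$ if $a=a_1$, and $q_2<0$ if $a=a_2$.

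\textbf{Step 2: A common zero.} By Tietze's theorem, $q_1$ has a continuous extension $\hat q_1$ to $\mathcal Q$ that is positive on the side $b=b_1$ and negative on the side $b=b_2$. The subsets $\mathcal C_1=\{a=a_1\}$ and $\mathcal C_2=\{a\ge a_2\}$ of $\mathcal Q$ are compact and disjoint. By Step 1, we can extend $q_2|_{\mathcal Z}$ by a positive function on $\mathcal C_1$ and a negative function on $\mathcal C_2$, and then to a continuous function $\hat q_2$ on $\mathcal Q$. By Proposition \ref{top}, $\hat q_2<0$ for $\eta=0$ and $\hat q_2>0$ for $\eta=\eta_2$.

The Poincar\'e--Miranda theorem gives a common zero of $\hat q_1$ and $\hat q_2$. It lies outside $\mathcal C_1\cup\mathcal C_2$, hence in $\Omega$, hence in $\mathcal Z$. So $q_1=q_2=0$ at this point.

\textbf{Step 3: Conclusion.} At this point \eqref{q2} gives $\Lambda=O(1)$ and $B_0=o(1)$. Thus $\beta=B_0$, and the two solutions of \eqref{ODE} have the same four values at $y=1$. Together they form a solution on $(0,\infty)$ that is smooth at the origin, has $H>0$, and satisfies \eqref{limits} with $\eta>0$. Formula \eqref{ansatz} defines the required solution, with $A_1=(\eta/\gamma)^\alpha$ and $A_2=2\alpha(b-D)$. All smallness conditions on $\alpha$ depend only on $D$, and they determine $\gamma_0$.
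\end{proof}

\section{Stability estimates}
We now fix $\gamma\ge\gamma_0$ and the self-similar solution $(\sigma_*,v_*)$. Constants may depend on both. By Lemma \ref{infty}, $p_*$ and $Z_*=(\nabla\sigma_*,v_*)$ satisfy
\begin{equation}\label{decay}
\frac1C\le(|x|^2+|t|)\,p_*\le C,\qquad|\nabla^jZ_*|\le C(|x|^2+|t|)^{-\frac{1+j}2}\quad(j=0,1).
\end{equation}
No symmetry is assumed in this section.

For a pair $z=(\zeta,\tilde v)$ we write $\z=(\nabla\zeta,\tilde v)$. Let $\X$ be the Banach space of pairs for which $\z$ and $\nabla\z$ are continuous and vanish at infinity, with the norm
\[
\|z\|=|\zeta(0)|+\|\z\|_{L^\infty}+\|\nabla\z\|_{L^\infty}.
\]
We identify $z$ with $(\zeta(0),\z)$. The function $\zeta$ may be unbounded, but $|\zeta(x)|\le C\langle x\rangle\|z\|$ and $\zeta(x)/|x|\to0$ at infinity. Cutting off and mollifying, we see that $C_c^\infty$ is dense in $\X$. On differences of solutions, the scaling \eqref{scaling} acts by
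\[
\mathcal R_\ell z=\big(\zeta(\ell\,\cdot),\ \ell\,\tilde v(\ell\,\cdot)\big).
\]

Let $C_0=\max\{1,\|\Gamma\|_{L^1}\}$, and fix $\ell\in(0,1)$ with $C_0\ell<\ell^{1/2}$. Since $Z_*(0,t)=0$, the linearization of \eqref{par} at $(\sigma_*,v_*)$ is
\begin{equation}\label{linz}
\partial_t\z=\mathcal A\z+\mathcal L(t)z,\qquad\partial_t\zeta(0,t)=(D\Delta\zeta-\nabla\cdot\tilde v)(0,t),
\end{equation}
where
\[
\mathcal L(t)z=\mathcal B(Z_*,\nabla\z)+\mathcal B(\z,\nabla Z_*)-\big(0,\ p_*(\nabla\zeta+\alpha^{-1}\zeta\nabla\sigma_*)\big).
\]
The first component of $\mathcal L(t)z$ is a gradient. By \eqref{decay},
\begin{equation}\label{Lbound}
|\mathcal L(t)z|(x)\le C\langle x\rangle^{-1}\|z\|,\qquad-1\le t\le-\ell^2 .
\end{equation}
Using \eqref{kernel} and Duhamel's formula, we can therefore solve \eqref{linz} uniquely in $C([-1,-\ell^2];\X)$. This defines a bounded operator on $\X$,
\[
\mathcal M:\ z(-1)\mapsto\mathcal R_\ell\,z(-\ell^2).
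\]

\begin{lemma}\label{spec}
There are numbers $0<r_1<r<r_2$ with $\ell<r<\ell^{1/2}$, and an $\mathcal M$-invariant splitting $\X=\X_s\oplus\X_u$ with bounded projections $P_s,P_u$, such that $\dim\X_u<\infty$, $\mathcal M$ is invertible on $\X_u$, and
\[
\|\mathcal M^iP_s\|\le Cr_1^i,\qquad\|\mathcal M^{-i}P_u\|\le Cr_2^{-i}\qquad(i\ge0).
\]
\end{lemma}
\begin{proof}
The operator
\[
\mathcal M_0(\zeta(0),\z)=\big(0,\ \ell\,(e^{(1-\ell^2)\mathcal A}\z)(\ell\,\cdot)\big)
\]
has norm at most $C_0\ell$. The difference $\mathcal M-\mathcal M_0$ consists of a scalar component and the rescaling of
\[
\int_{-1}^{-\ell^2}e^{(-\ell^2-t)\mathcal A}\mathcal L(t)z(t)\,dt .
\]
By \eqref{kernel} and \eqref{Lbound}, this integral and its gradient are bounded by $C\langle x\rangle^{-1}\|z(-1)\|$. The gradient is also bounded in $C^{1/2}$, since $\nabla e^{t\mathcal A}$ maps $L^\infty$ to $C^{1/2}$ with norm $O(t^{-3/4})$ for $t\le1$. By the Arzel\`a--Ascoli theorem, $\mathcal M-\mathcal M_0$ is compact.

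The analytic Fredholm theorem now shows that, outside the closed disc of radius $C_0\ell$, the spectrum of $\mathcal M$ consists of isolated eigenvalues of finite algebraic multiplicity. Choose $r\in(C_0\ell,\ell^{1/2})$ such that the circle of radius $r$ contains no spectrum. The Riesz projections for its interior and exterior are real. They have the stated properties by the spectral radius formula.
\end{proof}

Let $(\sigma,v)$ be a solution from Lemma \ref{local}, starting at $t=-1$. Put
\[
z=(\zeta,\tilde v)=(\sigma-\sigma_*,\,v-v_*),\qquad t_i=-\ell^{2i},\qquad z_i=\mathcal R_{\ell^i}z(t_i).
\]
The pressure is exponential in $\zeta$, so the norm of $\X$ does not control it. We use a separate one-sided bound.

\begin{lemma}\label{step}
Let $\delta>0$ be small, and assume that $p\le4(p_*+\delta^2)$ at $t=-1$. Suppose that the solution exists on $[-1,t_i]$ and that $\|z_j\|\le3\delta r^j$ for $0\le j\le i$. Then it exists on $[-1,t_{i+1}]$, and
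\begin{gather}
\|\mathcal R_{\ell^i}z(t)\|+\|\zeta(t)-\zeta(t_i)\|_{L^\infty}\le C\delta r^i\qquad(t_i\le t\le t_{i+1}),\label{s1}\\
\|z_{i+1}-\mathcal Mz_i\|\le C\delta^2r^i,\label{s2}
\end{gather}
with $C$ independent of $i$ and $\delta$.
\end{lemma}
\begin{proof}
We use induction on $i$. Summing \eqref{s1} over the earlier steps gives $\|\zeta(t_i)-\zeta(-1)\|_{L^\infty}\le1/2$. Consider the times $t\in[t_i,t_{i+1}]$ up to which the solution exists and the left side of \eqref{s1} is at most $1/2$. Since $p=p_*e^{\zeta/\alpha}$, \eqref{decay} gives, for such times,
\[
p(x,t)\le4e^{1/\alpha}p_*(x,t)\Big(1+\frac{\delta^2}{p_*(x,-1)}\Big)\le C_1\big(p_*(x,t)+\delta^2\big),
\]
with a fixed $C_1\ge1$.

Now rescale by $\ell^i$, keeping the same notation. The time interval becomes $[-1,-\ell^2]$, the self-similar solution is unchanged, and $p\le C_1(p_*+\delta^2\ell^{2i})$. The difference $z$ solves \eqref{linz} up to terms that are quadratic in $(\z,\nabla\z)$ and the pressure remainder
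\[
\mathsf r=(p-p_*)\nabla\zeta+(p-p_*-\alpha^{-1}p_*\zeta)\nabla\sigma_* .
\]
Where $p\le2C_1p_*$, Taylor's formula and $p_*\le C\langle x\rangle^{-2}$ give
\[
|\mathsf r|\le Cp_*\big(|\zeta||\nabla\zeta|+\zeta^2\big)\le C\|z\|^2 .
\]
Where $p>2C_1p_*$, we have $p\le2C_1\delta^2\ell^{2i}$, and both coefficients in $\mathsf r$ lie in $[0,p]$. Hence all error terms are bounded in $L^\infty$ by $C(\|z\|^2+\delta^2r^i)$.

Duhamel's formula and Gronwall's inequality with the kernel $t^{-1/2}$ now give $\|z(t)\|\le C\delta r^i$. By $\eqref{par}_1$, $\|\partial_t\zeta\|_{L^\infty}\le C\|z\|$. This proves \eqref{s1} for the times considered. By continuity and Lemma \ref{local}, these times fill the whole interval. The error terms are then $O(\delta^2r^i)$. Subtracting the solution of \eqref{linz} with data $z_i$ and repeating the estimate, we obtain \eqref{s2}.
\end{proof}

\begin{proposition}\label{stab}
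There are a finite-dimensional space $\mathbb V\subset C_c^\infty(\R^3)$ and $\delta>0$ with the following property. Let $(\sigma^\flat-\bar\sigma,v^\flat)\in H^\infty$ for some constant $\bar\sigma$, and assume that
\begin{equation}\label{hyp}
\|(\sigma^\flat,v^\flat)-(\sigma_*,v_*)(-1)\|\le\delta^2,\qquad\gamma e^{\sigma^\flat/\alpha}\le2p_*(\cdot,-1)+\delta^2 .
\end{equation}
Then there is $z^\sharp\in\mathbb V$ with $\|z^\sharp\|\le\delta$ such that the solution of \eqref{par} with data $(\sigma^\flat,v^\flat)+z^\sharp$ at $t=-1$ exists on $[-1,0)$ and satisfies \eqref{s1} for all $i\ge0$. The same statement holds within the class of spherically symmetric functions.
\end{proposition}
\begin{proof}
Since $C_c^\infty$ is dense in $\X$ and $\dim\X_u<\infty$, there is a linear map $\mathcal E:\X_u\to C_c^\infty$ with $P_u\mathcal E=\mathrm{id}$. Let $\mathbb V=\mathcal E\X_u$, and let $z^\flat$ be the difference in \eqref{hyp}. For $\psi\in\X_u$ with $\|\psi\|\le\delta^{3/2}$, take
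\[
z^\sharp=\mathcal E(\psi-P_uz^\flat),\qquad z_0=z^\flat+z^\sharp .
\]
Then $P_uz_0=\psi$ and $\|z_0\|+\|z^\sharp\|\le C\delta^{3/2}$. All norms on $\mathbb V$ are equivalent, so the initial pressure bound of Lemma \ref{step} holds for small $\delta$.

Let $\theta:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
\[
f_i(\psi)=(z_{i+1}-\mathcal Mz_i)\prod_{j=0}^i\theta\Big(\frac{\|z_j\|}{\delta r^j}\Big),
\]
with the convention that $f_i=0$ from the first index at which a factor vanishes. Lemma \ref{step} applies under the weaker bounds $\|z_j\|\le3\delta r^j$. Together with Lemma \ref{local}, it shows that each $f_i$ is well defined and continuous in $\psi$, and that $\|f_i\|\le C\delta^2r^i$. By Lemma \ref{spec}, the map
\[
\psi\mapsto-\sum_{j\ge0}\mathcal M^{-j-1}P_uf_j(\psi)
\]
is continuous, and its values have norm at most $C\delta^2\le\delta^{3/2}$. Brouwer's theorem gives a fixed point.

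For this $\psi$, define $\hat z_0=z_0$ and $\hat z_{i+1}=\mathcal M\hat z_i+f_i$. Then
\[
\hat z_i=\mathcal M^iP_sz_0+\sum_{j<i}\mathcal M^{i-j-1}P_sf_j-\sum_{j\ge i}\mathcal M^{i-j-1}P_uf_j,
\]
so that $\|\hat z_i\|\le C\delta^{3/2}r^i\le\delta r^i$. By induction, every factor $\theta$ equals $1$ and $z_i=\hat z_i$. Lemma \ref{step} therefore applies for all $i$.

Both $\mathcal M$ and the nonlinear flow preserve spherical symmetry. Averaging over $O(3)$ shows that symmetric $C_c^\infty$ pairs are dense in the symmetric subspace of $\X$. The whole section can thus be carried out in that subspace, which gives the last assertion.
\end{proof}

\section{Proof of Theorem \ref{main}}
Let $\chi$ be smooth and radial, with $0\le\chi\le1$, $\chi=1$ for $|x|\le1$ and $\chi=0$ for $|x|\ge2$. Write $\chi_R=\chi(\cdot/R)$. For $\vartheta\in(0,1)$ and $R\ge1$, set $e^{\bar\sigma}=\vartheta R^{-2\alpha}$ and
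\[
\sigma^\flat=\chi_R\,\sigma_*(\cdot,-1)+(1-\chi_R)\bar\sigma,\qquad v^\flat=\chi_R\,v_*(\cdot,-1).
\]
By \eqref{decay}, $|\sigma_*(x,-1)-\bar\sigma|\le C+|\log\vartheta|$ for $R\le|x|\le2R$. Hence
\[
\|z^\flat\|\le\frac{C(1+|\log\vartheta|)}R,\qquad\gamma e^{\sigma^\flat/\alpha}\le p_*(\cdot,-1)+\gamma R^{-2}.
\]
Given $\vartheta$, choose $R$ so large that \eqref{hyp} holds and all elements of $\mathbb V$ are supported in $|x|\le R$. The symmetric version of Proposition \ref{stab} gives a smooth solution of \eqref{QNS} on $[-1,0)$. Its data equal $(e^{\bar\sigma},0)$ for $|x|\ge2R$.

\textbf{Step 1: The blow-up rates.} Recall that $r^i\le\ell^{i/2}=|t_i|^{1/4}$. By \eqref{s1}, $\|\z(t)\|_{L^\infty}\le C|t|^{-1/4}$. Since $u-u_*=\tilde v-D\nabla\zeta$, we get
\[
\|u(t)-u_*(t)\|_{L^\infty}\le C|t|^{-1/4},\qquad\lim_{t\uparrow0}|t|^{1/2}\|u(t)\|_{L^\infty}=\alpha\|U\|_{L^\infty}\in(0,\infty).
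\]
Summing \eqref{s1}, we also get
\begin{equation}\label{zsum}
\|\zeta(t)-\zeta(t_i)\|_{L^\infty}\le Cr^i,\qquad t_i\le t<0 .
\end{equation}
Take $i=0$. Then $\rho(x,t)$ is comparable to $\rho(x,-1)\rho_*(x,t)/\rho_*(x,-1)$. By \eqref{decay}, it is therefore comparable to $1+(|x|^2+|t|)^{-\alpha}$, with constants depending on the data.

If $|x|^2+|t|\le1$, let $i$ be the largest integer with $\ell^{2i}\ge|x|^2+|t|$. Then $|\zeta(x,t_i)|\le C\|z_i\|\le Cr^i$, and \eqref{zsum} gives
\[
|\zeta(x,t)|\le C(|x|^2+|t|)^{1/4}.
\]
For $|x|^2+|t|>1$ the same bound follows from $|\zeta(x,t)|\le C\log(2+|x|)$. These are the estimates \eqref{rates} and \eqref{asymp}, with blow-up time $0$.

\textbf{Step 2: The far-field density and the energy.} At $t=-1$ and for $|x|\le2R$,
\[
\rho+e^{\bar\sigma}\le C|x|^{-2\alpha},\qquad|u|+|\nabla\sigma|\le C(1+|\log\vartheta|)\,|x|^{-1},
\]
with $C$ independent of $R$ and $\vartheta$. Since $2\alpha\gamma=2+2\alpha<3$, the energy of these data is at most $C(1+|\log\vartheta|)^2R^{1-2\alpha}$.

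Apply \eqref{scaling} with the factor $\ell_0=R(\bar\rho/\vartheta)^{1/(2\alpha)}$, and translate time by $T=\ell_0^{-2}$. The new solution starts at $t=0$, has far-field density $\bar\rho$, and satisfies \eqref{rates} and \eqref{asymp}. Its initial energy obeys
\[
E_0\le C(1+|\log\vartheta|)^2\Big(\frac\vartheta{\bar\rho}\Big)^{\frac{1-2\alpha}{2\alpha}},
\]
which is less than $E$ if $\vartheta$ was chosen small enough.

By Lemma \ref{local}, this is the only strong solution with its data. Since $\rho(0,t)\to\infty$ as $t\uparrow T$ and $H^3(\R^3)\subset L^\infty$, its lifespan is $T$. \qed

\end{document}
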